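\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Complex symplectic manifolds with large fundamental groups}
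\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every even complex dimension at least six, we construct compact complex symplectic manifolds whose fundamental groups surject onto free groups of arbitrary rank. It follows that the Betti numbers of compact complex symplectic manifolds of a fixed dimension are unbounded, and that these manifolds cannot all be assembled from hyperk\"ahler manifolds and solvmanifolds. The examples are Lagrangian torus bundles, and we show that no such bundle of smaller dimension has these properties. We also realize every finitely generated group of automorphisms of a compact complex symplectic manifold as the monodromy of a compact complex symplectic fiber bundle.
\end{abstract}

\maketitle

\section{Introduction}

A complex manifold $X$ is complex symplectic if it carries a closed holomorphic $2$-form $\sigma$ of maximal rank at every point. When $X$ is compact and K\"ahler, a finite cover splits as the product of a torus and of simply connected hyperk\"ahler manifolds \cite{Beauville}, so that $\pi_1(X)$ is virtually Abelian. Without the K\"ahler hypothesis this decomposition fails \cite[Remark 2.9]{ACRT}. Nilmanifolds and solvmanifolds give many non-K\"ahler examples, which were studied systematically by Bazzoni, Freibert, Latorre and Tardini \cite{BFLT}. The simply connected examples of Guan and Bogomolov \cite{Guan,Bogomolov} are resolutions of finite quotients of nilmanifolds; see \cite{KR,Rios} for recent work on their topology.

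To our knowledge, all compact examples in the literature come from hyperk\"ahler manifolds and solvmanifolds, and all of them have virtually solvable fundamental group. The neighboring geometries behave very differently. Every finitely presented group is the fundamental group of a compact real symplectic manifold \cite{Gompf}, even of one with $c_1=0$ \cite{FP}, and of a compact complex manifold \cite{Taubes}. None of these constructions produces a holomorphic symplectic form. This leads to two questions:
\begin{itemize}
\item Is there a structure theorem for compact complex symplectic manifolds in which solvmanifolds take the place of tori? In particular, is the fundamental group always virtually solvable?
\item Are the Betti numbers of a compact complex symplectic manifold bounded in terms of its dimension, as they are for surfaces and for solvmanifolds?
\end{itemize}
We answer both in the negative.

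\begin{theorem*}
For all $n\geq 3$ and $k\geq 2$ there is a compact complex symplectic manifold $X$ of complex dimension $2n$ such that $\pi_1(X)$ surjects onto the free group of rank $k$, and $b_j(X)\geq k$ for all $0<j<4n$.
\end{theorem*}

The starting point is the cotangent extension of \cite[Section 5]{BFLT}, which builds Lagrangian torus bundles over locally homogeneous spaces. Homogeneity is not essential to it: a closed manifold with an integral affine structure is enough. The main work is to find such a manifold with large fundamental group. We remove twelve circles from a flat $3$-torus, deform the affine structure of the complement by an explicit formula, close each end with a flat Hopf torus, and take the double. The units of a cubic field make the result integral.

We obtain every finitely generated group as a quotient of $\pi_1(X)$, but we do not realize every finitely presented group as $\pi_1(X)$ itself. Nor do our examples address the boundedness problem for simply connected manifolds raised in \cite{KR}.

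The paper is organized as follows.
\begin{itemize}
\item Section \ref{sec:prelim} collects the facts on affine manifolds that we need.
\item In Section \ref{sec:cotangent} we attach a compact complex symplectic manifold to each closed integral affine manifold, see Proposition \ref{pro:cotangent}.
\item Section \ref{sec:base} contains the construction of the affine $3$-manifold. The deformation is given in Proposition \ref{pro:deformation}, the ends are closed in Lemma \ref{le:cap}, and the outcome is Theorem \ref{th:base}.
\item In Section \ref{sec:examples} we prove the theorem above, see Theorem \ref{th:main}. In Corollary \ref{co:monodromy} we deduce that complex symplectic fiber bundles can have any finitely generated monodromy group.
\item Section \ref{sec:four} shows that the dimension is optimal among Lagrangian torus bundles: in complex dimension at most four their fundamental groups are virtually solvable, see Theorem \ref{th:four}.
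\end{itemize}

\section{Preliminaries}\label{sec:prelim}

Manifolds are connected, and $F_k$ is the free group of rank $k$. A \emph{Lagrangian torus bundle} is a holomorphic submersion from a complex symplectic manifold whose fibers are compact, connected and Lagrangian. The fibers are then complex tori.

Let $V=\bR^m$. An \emph{affine structure} on an $m$-manifold $B$, possibly with boundary, is an atlas with values in $V$ whose transition maps are locally affine. Equivalently, it is given by a \emph{holonomy} homomorphism $\rho\colon\pi_1(B)\to\Aff(V)$ and a $\rho$-equivariant immersion $\dev\colon\widetilde B\to V$, the \emph{developing map}. The linear parts of the maps $\rho(\gamma)$ form the \emph{linear holonomy}.

\begin{definition}
An affine structure is \emph{integral} if its linear holonomy preserves a lattice $\Lambda\subset V$. No condition is imposed on the translation parts.
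\end{definition}

We use the Ehresmann--Thurston principle in the following elementary form.

\begin{lemma}\label{le:ET}
Let $N$ be a compact manifold with boundary, with an affine structure $(\rho_0,\dev_0)$. Let $\rho_\eps\colon\pi_1(N)\to\Aff(V)$ be homomorphisms which converge pointwise to $\rho_0$ as $\eps\to0$. Then for small $\eps$ there are affine structures $(\rho_\eps,\dev_\eps)$ on $N$ such that $\dev_\eps\to\dev_0$ in $C^1$ on compact sets.
\end{lemma}

\begin{proof}
Choose a compactly supported smooth function $\chi$ on $\widetilde N$ with $\sum_\gamma\chi(\gamma^{-1}p)=1$ for all $p$, and set
\[
\dev_\eps(p)\coloneqq\sum_{\gamma\in\pi_1(N)}\chi(\gamma^{-1}p)\,\rho_\eps(\gamma)\big(\dev_0(\gamma^{-1}p)\big).
\]
Affine maps preserve barycenters, so $\dev_\eps$ is $\rho_\eps$-equivariant. The sum is locally finite, which gives the convergence. For small $\eps$ the map $\dev_\eps$ is thus an immersion on a compact fundamental domain, hence everywhere.
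\end{proof}

Let $A\subset\SL(3,\bR)$ be the group of diagonal matrices with positive entries. Integrality will come from number fields, as it does for Inoue surfaces and Oeljeklaus--Toma manifolds \cite{OT}.

\begin{lemma}\label{le:units}
There is a lattice $\Lambda\subset\bR^3$ such that
\[
A_\Lambda\coloneqq\{a\in A\mid a^q\Lambda=\Lambda\text{ for some integer }q\geq1\}
\]
is dense in $A$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the ring of integers of a totally real cubic field, placed in $\bR^3$ by the three real embeddings. The totally positive units act on $\Lambda$ by elements of $A$. By Dirichlet's unit theorem they form a lattice in $A\cong\bR^2$, and $A_\Lambda$ contains the rational span of this lattice.
\end{proof}

\section{The cotangent extension of an integral affine manifold}\label{sec:cotangent}

The following construction is standard, see for instance \cite{ACD}. It is the geometric counterpart of the cotangent extension of \cite{BFLT} with vanishing cocycle.

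Let $B$ be a closed integral affine $m$-manifold, with lattice $\Lambda\subset V$ and dual lattice $\Lambda^*\subset V^*$. Consider the torus
\[
\mathbb T\coloneqq V/\Lambda\times(V^*\otimes\bC)/(\Lambda^*\oplus i\Lambda^*)
\]
of real dimension $3m$. If $L$ is the linear part of $\rho(\gamma)$, let $\gamma$ act on $\widetilde B\times\mathbb T$ by $\gamma(b,v,\xi)=(\gamma b,Lv,\xi\circ L^{-1})$. We set
\[
X(B)\coloneqq(\widetilde B\times\mathbb T)/\pi_1(B).
\]

\begin{proposition}\label{pro:cotangent}
$X(B)$ is a compact complex symplectic manifold of complex dimension $2m$ and the total space of a Lagrangian torus bundle. Moreover, $\pi_1(X(B))\cong\bZ^{3m}\rtimes\pi_1(B)$.
\end{proposition}

\begin{proof}
Put $w\coloneqq\dev(b)+iv$. Then $(w,\xi)$ are local coordinates with values in $(V\oplus V^*)\otimes\bC$. Their transition maps are translations composed with maps $(w,\xi)\mapsto(Lw,\xi\circ L^{-1})$. These are holomorphic and preserve
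\[
\sigma\coloneqq\sum_{j=1}^m d\xi_j\wedge dw_j .
\]
Forgetting $\xi$ gives a holomorphic submersion onto $(\widetilde B\times V/\Lambda)/\pi_1(B)$, whose fibers are Lagrangian tori. Finally, $X(B)\to B$ is a $\mathbb T$-bundle with the section $v=\xi=0$.
\end{proof}

\section{An integral affine three-manifold with large fundamental group}\label{sec:base}

In this section the indices $i,j$ run through $\bZ/3$, and $\Lambda$ is the lattice of Lemma \ref{le:units}. The general plan is to deform the holonomy of toral ends to diagonal matrices, add totally geodesic tori, and double. It is borrowed from convex projective geometry, see Benoist \cite{Benoist} and Ballas, Danciger and Lee \cite{BDL}.

\subsection{Twelve circles in the three-torus}

Let $T^3=\bR^3/2\pi\bZ^3$, with coordinates $x_i\in[-\pi,\pi]$. Set
\[
h\coloneqq\cos x_1+\cos x_2+\cos x_3,\qquad \Sigma\coloneqq h^{-1}(0),\qquad o\coloneqq(\tfrac\pi2,\tfrac\pi2,\tfrac\pi2).
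\]
We write $\iota$ for the point reflection $x\mapsto2o-x$, both on $\bR^3$ and on $T^3$. It satisfies $h\circ\iota=-h$. Fundamental groups are based at $o\in\Sigma$.

\begin{lemma}\label{le:sigma}
$\Sigma$ is a closed connected surface of genus three, $\pi_1(\Sigma)\to\pi_1(T^3)$ is onto, and $\iota$ acts as $-1$ on $H_1(\Sigma;\bR)$.
\end{lemma}

\begin{proof}
The Morse function $h$ has one minimum and three critical points of index one below the level $0$. Hence $\{h\leq0\}$ and its image $\{h\geq0\}$ under $\iota$ are handlebodies of genus three, and $\Sigma$ is a Heegaard surface. This proves the first two assertions. The eight fixed points of $\iota$ lie on $\Sigma$, so the surface $\Sigma/\iota$ has Euler characteristic $(-4+8)/2=2$. It is a sphere, and so $\iota$ fixes no non-zero class in $H_1(\Sigma;\bR)$.
\end{proof}

Consider the three annuli $D_i$ and their boundary circles $L_i^\pm$, given by
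\[
D_i\coloneqq\{x_{i+2}=0,\ |x_{i+1}|\leq1\},\qquad L_i^\pm\coloneqq\{x_{i+2}=0,\ x_{i+1}=\pm1\}.
\]
The circle $L_i^\pm$ is parallel to the basis vector $e_i$, and the six circles are pairwise disjoint. We have $h\geq\cos1>0$ on $D_i$. Hence the six circles $\iota(L_i^\pm)$ lie on the other side of $\Sigma$.

Let $N$ be the complement in $T^3$ of thin round open tubes of equal radius around these twelve circles. Then
\[
N=N_+\cup_\Sigma N_-,\qquad N_+\coloneqq N\cap\{h\geq0\},\qquad N_-\coloneqq\iota(N_+).
\]
The flat structure of $T^3$ restricts to an affine structure $(\rho_0,\dev_0)$ on $N$, whose holonomy consists of translations in $2\pi\bZ^3$. We normalize $\dev_0$ so that it sends the base point to $o\in\bR^3$.

It is easier to compute in a larger space than $N_+$. Let $W\subset T^3$ be the complement of the six circles $L_i^\pm$ and of the edges of the cube $[-\pi,\pi]^3$. Since $h\leq-1$ on these edges, $N_+\subset W$. We cut $W$ along the twelve walls
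\[
C_i^\pm\coloneqq\{x_{i+2}=0,\ 1<\pm x_{i+1}<\pi\},\qquad G_i^\pm\coloneqq\{x_i=\pi,\ 0<\pm x_{i+1}<\pi\}.
\]
The complement of their closures is a subset of the open cube which contains $o$ and is star-shaped about the origin. Let $m_i^\pm$ be the loop which crosses $C_i^\pm$ once, with $x_{i+2}$ increasing, and meets no other wall. Let $t_i^\pm$ be the loop which crosses $G_i^\pm$ once, with $x_i$ increasing, and meets no other wall. We compose loops from left to right.

\begin{lemma}\label{le:presentation}
The group $\pi_1(W)$ has generators $m_i^\pm,t_i^\pm$ and defining relations
\begin{align}
m_i^+t_i^+=t_i^+m_i^+,\qquad m_i^-t_i^-&=t_i^-m_i^-,\label{eq:rel1}\\
m_{i-1}^+t_i^+&=t_i^-m_{i-1}^-.\label{eq:rel2}
\end{align}
\end{lemma}

\begin{proof}
The six walls $C_i^\pm$ are pairwise disjoint, so closures of walls meet in $W$ only on the faces of the cube. On the face $x_i=\pi$ they meet along three disjoint arcs. Two of them are the arcs $\{x_{i+2}=0,\ \pm x_{i+1}>1\}$, where $C_i^\pm$ crosses $G_i^\pm$. The third is $\{x_{i+1}=0\}$. It separates $G_i^+$ from $G_i^-$, and along it $C_{i-1}^+$ continues as $C_{i-1}^-$.

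After removing these nine arcs, each wall is a disc. Indeed, $C_i^\pm$ becomes a rectangle, and $G_i^\pm$ becomes a rectangle slit from its puncture to one side. We have decomposed $W$ into one simply connected chamber, twelve discs and nine arcs. By general position, the discs give generators of $\pi_1(W)$, and small loops around the arcs give defining relations. The first two arcs on each face give \eqref{eq:rel1}, and the third gives \eqref{eq:rel2}.
\end{proof}

Join $o$ to the boundary of the tube around $L_i^\pm$ by going straight to the origin and then along the $x_{i+1}$-axis. The fundamental group of this boundary torus is generated by a \emph{longitude}, which is a parallel copy of $L_i^\pm$ inside $D_i$, and a \emph{meridian}. The longitude meets only the wall $G_i^\pm$, and the meridian meets only $C_i^\pm$. With suitable orientations they therefore represent $t_i^\pm$ and $m_i^\pm$. For the six tubes in $N_-$ we use the images of these paths and loops under $\iota$.

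In each of the twelve cases, $\dev_0$ wraps the corresponding lift of the boundary torus around a line in $\bR^3$. We call this line its \emph{axis}.

\subsection{Deforming the holonomy}

\begin{proposition}\label{pro:deformation}
For small $\eps>0$ there are homomorphisms $\rho_\eps\colon\pi_1(N)\to\Aff(\bR^3)$, with linear parts in $A_\Lambda$, such that $\rho_\eps\to\rho_0$ as $\eps\to0$ and the following holds. For each boundary torus, with axis parallel to $e_i$ say:
\begin{enumerate}[(a)]
\item the images of the longitude and of the meridian have a common fixed point $P$;
\item as $\eps\to0$, the $i$-th coordinate of $P$ tends to infinity in absolute value, and the other two tend to those of the axis;
\item the linear part of the image of the longitude has $i$-th entry larger than $1$, and its other two entries are smaller than $1$.
\end{enumerate}
Moreover, $\rho_\eps(\pi_1(\Sigma))$ consists of translations, which span $\bR^3$.
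\end{proposition}

\begin{proof}
By Lemma \ref{le:units} we may choose $a_i=\diag(e^{\alpha_{i1}},e^{\alpha_{i2}},e^{\alpha_{i3}})\in A_\Lambda$ with
\begin{equation}\label{eq:alpha}
\eps^2<\alpha_{ii}<2\eps^2,\qquad \eps<\alpha_{i,i+1}<2\eps .
\end{equation}
Put $\beta_i\coloneqq\alpha_{i+1,i}$. Since $\det a_{i+1}=1$, we have $-4\eps<\beta_i<-\eps$. Define points of $\bR^3$ by
\begin{equation}\label{eq:points}
Q\coloneqq\sum_j\frac{2}{\beta_j}\,e_j,\qquad P_i^+\coloneqq\frac{2\pi}{\beta_i}\,e_i+e_{i+1},\qquad P_i^-\coloneqq Q+a_{i-1}(P_i^+-Q).
\end{equation}
For $a\in A$ and $P\in\bR^3$, let $S(a,P)$ be the affine map $x\mapsto P+a(x-P)$. We set
\[
\rho^+(m_i^\pm)\coloneqq S(a_i,P_i^\pm),\qquad \rho^+(t_i^\pm)\coloneqq S(a_{i+1}^{-1},P_i^\pm).
\]

\begin{claim}
These formulas define a homomorphism $\rho^+\colon\pi_1(W)\to\Aff(\bR^3)$.
\end{claim}

Diagonal affine maps with a common fixed point commute, so \eqref{eq:rel1} holds. For \eqref{eq:rel2}, move the origin to $Q$ and write $a=a_{i-1}$, $b=a_{i+1}^{-1}$. As $i-2=i+1$, the last equation in \eqref{eq:points} gives $P_i^-=aP_i^+$ and $P_{i-1}^+=bP_{i-1}^-$. Both sides of \eqref{eq:rel2} are sent to maps with linear part $ab$. Their translation parts are
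\[
(1-a)P_{i-1}^++a(1-b)P_i^+\qquad\text{and}\qquad(1-b)P_i^-+b(1-a)P_{i-1}^-,
\]
and these are equal.

\begin{claim}\label{cl:limit}
As $\eps\to0$, the point $P_i^\pm$ has coordinates
\[
x_i=2\pi/\beta_i+O(1),\qquad x_{i+1}\to\pm1,\qquad x_{i+2}\to0.
\]
Moreover, $\rho^+(m_i^\pm)$ tends to the identity, and $\rho^+(t_i^\pm)$ tends to the translation by $2\pi e_i$.
\end{claim}

For $P_i^+$ the first assertion is the definition. The coordinates of $P_i^--P_i^+=(a_{i-1}-1)(P_i^+-Q)$ in the positions $i$, $i+1$, $i+2$ are
\[
(e^{\alpha_{i-1,i}}-1)\frac{2\pi-2}{\beta_i},\qquad (e^{\beta_{i+1}}-1)\Big(1-\frac2{\beta_{i+1}}\Big),\qquad -(e^{\alpha_{i-1,i-1}}-1)\frac{2}{\beta_{i+2}} .
\]
By \eqref{eq:alpha}, the first is bounded, the second tends to $-2$, and the third tends to $0$. This proves the assertion for $P_i^-$.

All linear parts tend to the identity. The translation parts are $(1-a_i)P_i^\pm$ and $(1-a_{i+1}^{-1})P_i^\pm$, and their coordinates in the positions $i+1$ and $i+2$ tend to $0$. In position $i$ we find $O(\eps^2)\,O(\eps^{-1})\to0$ for the first, and $(1-e^{-\beta_i})(2\pi/\beta_i+O(1))\to2\pi$ for the second.

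\begin{claim}\label{cl:translations}
$\rho^+$ sends every loop in $\Sigma$ to a translation.
\end{claim}

For a loop $\gamma$ in $W$, the linear part of $\rho^+(\gamma)$ is $\prod_ia_i^{n_i}$. Here $n_i$ is the algebraic number of crossings of $\gamma$ with $C_i^+\cup C_i^-$, minus the number of its crossings with $G_{i+2}^+\cup G_{i+2}^-$. The closure of the latter union is the torus $\{x_{i+2}=\pi\}$. In $T^3$ it is homologous to the torus $\{x_{i+2}=0\}$, which is the closure of $C_i^+\cup D_i\cup C_i^-$. Hence $-n_i$ is the number of crossings of $\gamma$ with $D_i$. As $D_i\cap\Sigma=\emptyset$, the claim follows.

\medskip
We now restrict $\rho^+$ to $\pi_1(N_+)$, and define $\rho^-$ on $\pi_1(N_-)$ by
\[
\rho^-(\gamma)\coloneqq\iota\circ\rho^+(\iota_*\gamma)\circ\iota .
\]
By Claim \ref{cl:translations}, the restriction of $\rho^+$ to $\pi_1(\Sigma)$ is a homomorphism $\tau$ to the translation group $\bR^3$. By Lemma \ref{le:sigma} we have $\tau\circ\iota_*=-\tau$. Conjugation by $\iota$ also reverses translations, so $\rho^+$ and $\rho^-$ agree on $\pi_1(\Sigma)$. By van Kampen's theorem they define a homomorphism $\rho_\eps$ on $\pi_1(N)$. Its linear parts lie in the group $A_\Lambda$.

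Claim \ref{cl:limit} shows that $\rho_\eps\to\rho_0$ on $\pi_1(N_+)$. The same holds on $\pi_1(N_-)$, because $\rho_0(\gamma)=\iota\circ\rho_0(\iota_*\gamma)\circ\iota$. For the tori in $N_+$, property (a) holds by definition, (b) is Claim \ref{cl:limit}, and (c) follows from \eqref{eq:alpha} applied to $a_{i+1}$. Conjugation by $\iota$ does not change linear parts, so it transfers these properties to the tori in $N_-$. Finally, $\rho_0(\pi_1(\Sigma))=2\pi\bZ^3$ by Lemma \ref{le:sigma}, so the image of $\tau$ spans $\bR^3$ for small $\eps$.
\end{proof}

\subsection{Closing the ends with Hopf tori}

The deformed structure need not extend across the removed circles. However, by property (c), approaching the line through $P$ parallel to $e_i$ is equivalent, modulo the holonomy, to approaching the perpendicular plane through $P$. We add a quotient of this plane instead.

In the next lemma we write points of $\bR^3$ as $(u_1,u')$, with $u'=(u_2,u_3)$.

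\begin{lemma}\label{le:cap}
Let $T$ be a boundary torus of an affine $3$-manifold $N$, let $\ell,\mu$ generate $\pi_1(T)$, and let $f\colon\widetilde T\to\bR^3$ be induced by the developing map. Assume that:
\begin{enumerate}[1.]
\item $\rho(\ell)$ and $\rho(\mu)$ are linear maps in $A$, and $\rho(\ell)=\diag(\lambda_1,\lambda_2,\lambda_3)$ with $\lambda_1>1$ and $\lambda_2,\lambda_3<1$;
\item $u_1\neq0$ and $u'\neq0$ on $f(\widetilde T)$;
\item the vector field $R=u_2\partial_2+u_3\partial_3$ is transverse to $T$ and points into $N$;
\item a continuous argument $\vartheta$ of $u'\circ f$ satisfies, at some point $p$,
\[
|\vartheta(\ell p)-\vartheta(p)|<\pi,\qquad|\vartheta(\mu p)-\vartheta(p)-2\pi|<\pi .
\]
\end{enumerate}
Then there is a compact affine manifold with boundary $T\sqcup H$ which extends $N$ across $T$. Here $H$ is a torus which develops into the plane $u_1=0$, and the new transition maps lie in $\rho(\pi_1(T))$.
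\end{lemma}

\begin{proof}
We may assume that $u_1>0$ on $f(\widetilde T)$. Let $\Omega$ be the universal cover of $\bR^2\setminus\{0\}$. A positive diagonal $2\times2$ matrix has a unique lift to $\Omega$ which preserves each lifted quadrant. These lifts commute with each other and with the deck transformations, and they change the argument by less than $\pi/2$.

Let $\ell$ act on $\bR\times\Omega$ by this lift of $\rho(\ell)$. Let $\mu$ act by this lift of $\rho(\mu)$, followed by the deck transformation which adds $2\pi$ to the argument. By conditions 2 and 4, $f$ lifts to a $\bZ^2$-equivariant map $\widetilde T\to(0,\infty)\times\Omega$.

The element $\ell^p\mu^q$ changes the argument by $2\pi q$, up to an error less than $\pi/2$. If $q$ stays bounded and $|p|\to\infty$, then by condition 1 it changes both $\log|u'|$ and $\log u_1$ by amounts which tend uniformly to infinity. Hence $\bZ^2$ acts properly, and therefore freely, both on $\Omega$ and on the space $(0,\infty)\times\bR$ of pairs $(u_1,\arg u')$. The two quotients $H$ and $T'$ are surfaces with fundamental group $\bZ^2$, so they are tori. Consider
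\[
Z\coloneqq\big([0,\infty)\times\Omega\big)/\bZ^2\cong H\times[0,\infty).
\]
This is an affine manifold with boundary $H$, and the flow of $R$ makes its interior $Z^\circ$ a principal $\bR$-bundle over $T'$.

The lift of $f$ induces a map $T\to Z^\circ$. By condition 3, the composition $T\to T'$ is a local diffeomorphism. It induces an isomorphism of fundamental groups, so it is a diffeomorphism. Thus $T$ embeds as a section, and the flow of $R$ identifies $Z^\circ$ with $T\times\bR$. Each of the two halves of $T\times\bR$ contains exactly one of the two ends of $Z^\circ\cong H\times(0,\infty)$.

We check that the negative half contains the end at $H$. Follow a backward orbit $(u_1,e^{-s}u')$, with $s\to\infty$. Apply $\ell^{-p}$, where $p=p(s)\to\infty$ is chosen so that the second component returns to a fixed compact subset of $\Omega$. The first component becomes $\lambda_1^{-p}u_1$, which tends to $0$. So the orbit approaches $H$.

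It follows that $H\cup(T\times(-\infty,0])$ is a compact submanifold of $Z$ with boundary $T\sqcup H$. By condition 3, the developing map identifies a collar of $T$ in $N$ with a collar of $T$ in the positive half. The two affine structures therefore glue along $T$.
\end{proof}

\begin{theorem}\label{th:base}
For every $k$ there is a closed affine $3$-manifold $B$ such that:
\begin{enumerate}[1.]
\item the linear holonomy lies in $A$ and preserves $\Lambda$;
\item $\pi_1(B)$ surjects onto $F_k$;
\item the holonomy contains translations which span $\bR^3$, and an element whose linear part does not have the eigenvalue $1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Lemma \ref{le:ET} and Proposition \ref{pro:deformation} give affine structures $(\rho_\eps,\dev_\eps)$ on $N$. Fix a boundary torus $T$, with longitude $\ell$, meridian $\mu$ and fixed point $P$. Use the coordinates $u=x-P$, renumbered so that the axis is parallel to $e_1$. Condition 1 of Lemma \ref{le:cap} holds by (a) and (c).

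The map $\dev_0$ sends $\widetilde T$ onto a round cylinder about the axis, with $N$ on the outside. The angle about the axis is constant along $\ell$, and it increases by $2\pi$ along $\mu$, after replacing $\mu$ by its inverse if necessary. By (b) and the $C^1$-convergence of $\dev_\eps$, conditions 2, 3 and 4 hold on a compact fundamental domain of $\widetilde T$ when $\eps$ is small. Conditions 2 and 3 are invariant under $A$, so they hold on all of $\widetilde T$.

Fix an $\eps$ which works for all twelve tori and apply Lemma \ref{le:cap} to each of them. We get a compact affine manifold $\widehat N$ with twelve boundary tori, each of which develops into a plane $x_i=\mathrm{const}$. Let $B_0$ be the double of $\widehat N$. Near a boundary point we use a chart on the first copy of $\widehat N$ and, on the second copy, the same chart followed by the orthogonal reflection in that plane. A diagonal affine map which carries one such plane to another conjugates the two reflections. So these charts extend the atlases of the two copies to an affine structure on $B_0$.

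The linear holonomy of $B_0$ lies in the Abelian group generated by $a_1,a_2,a_3$ and the matrices $\diag(\pm1,\pm1,\pm1)$. Each generator has a power in $A$ which preserves $\Lambda$. Hence a finite cover $B_1$ of $B_0$ has property 1.

The manifold $B_0$ consists of two connected pieces glued along twelve disjoint surfaces. So $\pi_1(B_0)$ surjects onto $F_{11}$, the fundamental group of the graph with two vertices joined by twelve edges. The image of $\pi_1(B_1)$ has finite index in $F_{11}$, and so it has a finite index subgroup which is free of rank at least $k$. The corresponding finite cover $B$ of $B_1$ has properties 1 and 2. Suitable powers of the loops in $\Sigma$, and of a longitude, lift to $B$. This gives property 3.
\end{proof}

\begin{remark}
The manifold $B$ has a parallel volume form. It is not geodesically complete, since the Hopf tori $H$ are totally geodesic and incomplete. The construction thus leaves the range predicted by Markus' conjecture, according to which closed affine manifolds with parallel volume should be complete; see \cite{DGH} for the cases in which completeness is known. This cannot be avoided, because closed complete affine $3$-manifolds have virtually solvable fundamental group \cite{FG}.
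\end{remark}

\section{Compact complex symplectic manifolds with large fundamental groups}\label{sec:examples}

We can now prove the main result.

\begin{theorem}\label{th:main}
For all $n\geq3$ and $k\geq2$ there is a compact complex symplectic manifold $X$ of complex dimension $2n$ such that:
\begin{enumerate}[1.]
\item $X$ is the total space of a Lagrangian torus bundle;
\item $\pi_1(X)$ surjects onto $F_k$;
\item $b_j(X)\geq k$ for all $0<j<4n$;
\item if $n=3$, then $X$ has no non-zero holomorphic $1$-forms or vector fields.
\end{enumerate}
\end{theorem}

\begin{proof}
Properties 1--3 are preserved by taking the product with $E\times E$, for an elliptic curve $E$. So we may assume that $n=3$. Let $B$ be as in Theorem \ref{th:base} and let $X=X(B)$. Properties 1 and 2 follow from Proposition \ref{pro:cotangent}.

The manifold $B$ is orientable, so $b_1(B)=b_2(B)\geq k$. Write $\xi=\xi'+i\xi''$. The linear holonomy acts diagonally on the nine $1$-forms $dv_j,d\xi_j',d\xi_j''$ on $\mathbb T$, and it fixes their product. Let $\varphi$ be an invariant monomial of degree $q$ in these forms. The complementary monomial $\varphi^c$ is invariant too, and both define closed forms on $X$. For $\eta\in H^p(B;\bR)$ and $\eta'\in H^{3-p}(B;\bR)$ we have
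\[
\int_X\eta\wedge\varphi\wedge\eta'\wedge\varphi^c=\pm\operatorname{vol}(\mathbb T)\int_B\eta\wedge\eta' .
\]
By Poincar\'e duality on $B$, the map $\eta\mapsto\eta\wedge\varphi$ embeds $H^p(B;\bR)$ in $H^{p+q}(X;\bR)$. Products of the forms $dv_j\wedge d\xi'_j$ give invariant monomials of degrees $0,2,4,6$, and their complements have degrees $9,7,5,3$. With $p\in\{1,2\}$, the sum $p+q$ takes every value from $1$ to $11$. This proves 3.

For 4, pull a holomorphic $1$-form back to $\widetilde B\times\mathbb T$, and let $g$ be one of its coefficients in the frame $dw_j,d\xi_j$. The function $g$ is holomorphic, so it is constant along the compact Lagrangian fibers. Expanding in a Fourier series in $v$ and using the Cauchy--Riemann equations, we get
\[
g=\sum_{\nu\in\Lambda^*}c_\nu\,e^{2\pi\langle\nu,\,\dev(b)+iv\rangle},\qquad c_\nu\in\bC .
\]
If $\rho(\gamma)$ is the translation by $\tau\in\bR^3$, then $g$ is $\gamma$-invariant, and so $c_\nu(e^{2\pi\langle\nu,\tau\rangle}-1)=0$. These vectors $\tau$ span $\bR^3$, so $g$ is constant. The $1$-form is therefore a vector of $(V^*\oplus V)\otimes\bC$ fixed by the linear holonomy, and it vanishes by property 3 of Theorem \ref{th:base}. Finally, $\sigma$ identifies holomorphic vector fields with holomorphic $1$-forms.
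\end{proof}

Having a virtually polycyclic fundamental group is preserved by finite covers, fiber bundles, resolutions of finite quotients, bimeromorphic maps and deformations. Compact hyperk\"ahler manifolds and solvmanifolds have this property, while a group which surjects onto $F_2$ is not virtually polycyclic. We obtain:

\begin{corollary}
The manifolds of Theorem \ref{th:main} are not homotopy equivalent to any manifold built from compact hyperk\"ahler manifolds and solvmanifolds by these operations. In particular, they carry no K\"ahler metric compatible with their complex structure.
\end{corollary}

\subsection{Fiber bundles with prescribed monodromy}

A fiber bundle over a solvmanifold has solvable monodromy. Over the new examples there is no restriction.

\begin{corollary}\label{co:monodromy}
Let $(M,\sigma_M)$ be a compact complex symplectic manifold and let $\Gamma$ be a finitely generated group of biholomorphisms of $M$ preserving $\sigma_M$. Then there is a flat holomorphic $M$-bundle with monodromy group $\Gamma$, over a compact complex symplectic sixfold, whose total space is complex symplectic.
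\end{corollary}

\begin{proof}
Take $X$ as in Theorem \ref{th:main}, with $n=3$ and $k$ at least the number of generators of $\Gamma$. A surjection $\pi_1(X)\to F_k\to\Gamma$ defines the compact manifold $(\widetilde X\times M)/\pi_1(X)$, to which $\sigma+\sigma_M$ descends.
\end{proof}

\begin{example}
The group $\SL(2,\bZ)$ acts on $E\times E$ preserving the holomorphic $2$-form, and hence on the associated Kummer surface. The induced action on $H^2$ has kernel $\{\pm1\}$. We obtain compact complex symplectic eightfolds fibered in K3 surfaces, for which the monodromy on the cohomology of the fiber contains a non-Abelian free group.
\end{example}

\section{Lagrangian torus bundles in dimension four}\label{sec:four}

We finish by showing that Theorem \ref{th:main} does not hold for $n\leq2$. We use the following results about a closed affine manifold:
\begin{itemize}
\item if it is a surface, its Euler characteristic vanishes \cite{Benzecri};
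\item if its linear holonomy lies in $\SL(m,\bZ)$, its Euler characteristic vanishes \cite{Sullivan};
\item if it has a parallel volume form, its holonomy preserves no proper affine subspace \cite{GH};
\item if its holonomy is unipotent, it is complete, and so the holonomy homomorphism is injective \cite{FGH}.
\end{itemize}

\begin{theorem}\label{th:four}
Let $X\to Y$ be a Lagrangian torus bundle, with $X$ compact of complex dimension $2n\leq4$. Then $\pi_1(X)$ is virtually solvable.
\end{theorem}

\begin{proof}
The fibers are tori, so it suffices to treat $\pi_1(Y)$. By the action-angle theorem, the fibers are quotients of the cotangent spaces of $Y$ by a local system of lattices of closed holomorphic $1$-forms. Integrating a basis of this local system gives a holomorphic map $\Pi\colon\widetilde Y\to\bC^{2n}$. It is equivariant for affine maps with linear parts in $\SL(2n,\bZ)$, and $\re\Pi$ is the developing map of an integral affine structure on $Y$, modelled on $V=\bR^{2n}$. In particular $\chi(Y)=0$, which settles the case $n=1$.

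Let $n=2$. The flat bundle $TY$ is trivial on every embedded sphere, whereas $w_2(TY)$ is non-zero on a $(-1)$-curve. So $Y$ is a minimal surface with $c_2=0$. By the classification of surfaces \cite{BHPV,Teleman}, it is ruled over an elliptic curve, or a Hopf, Inoue, Kodaira or hyperelliptic surface, or a torus, or a properly elliptic surface. In all cases but the last, $\pi_1(Y)$ is virtually solvable. In the last case we may pass to a finite cover and assume that $Y$ is a principal bundle, with group an elliptic curve $E=\bC/(\bZ\omega_1+\bZ\omega_2)$, over a curve $C$ of genus at least two \cite{Wall}. We show that this is impossible.

\begin{claim}
$E$ acts on $Y$ by affine maps. Its generating vector fields $\zeta_1,\zeta_2$ have commuting nilpotent linear parts $K_1,K_2$, which commute with the linear holonomy.
\end{claim}

The periods $\omega_j$ define central elements of $\pi_1(Y)$. Let $V_1\subset V$ be the generalized $1$-eigenspace of the linear holonomy of $\omega_j$. The holonomy of $\omega_j$ has a unique fixed point in $V/V_1$. Its preimage in $V$ is invariant under the whole holonomy, so $V_1=V$. Thus $\omega_1,\omega_2$ act on $\Pi$ by commuting unipotent affine maps $g_1,g_2$.

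Write $\widetilde Y=\widetilde C\times\bC$. The entire map $z\mapsto\Pi(c,z)$ has polynomial growth, so it is a polynomial. The identity
\[
\Pi(c,z+s\omega_j)=\exp(s\log g_j)\,\Pi(c,z)
\]
is polynomial in $s$ and holds for $s\in\bZ$, hence for $s\in\bR$. Taking real parts proves the claim.

\medskip
The subspace $U\coloneqq K_1V+K_2V$ is proper and defines a parallel distribution on $Y$. The fields $\zeta_j$ are parallel modulo $U$, so $U'\coloneqq U+\bR\zeta_1+\bR\zeta_2$ is a parallel distribution as well. Both are $E$-invariant, and $U'$ contains the directions tangent to the fibers of $Y\to C$. There are four cases.
\begin{itemize}
\item $U'$ has rank two. Then the coordinates of $V/U'$ give $C$ an affine structure.
\item $U'$ has rank three. Then it descends to a line field on $C$.
\item $U'$ has rank four and $\dim V/U=2$. Then the leaves of $U$ are affine surfaces transverse to the fibers, and $E$ permutes them by affine maps. Again $C$ inherits an affine structure.
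\item $U'$ has rank four and $\dim V/U=1$. Then $V$ is a cyclic module over the local algebra $\bR[K_1,K_2]$, so every endomorphism commuting with $K_1$ and $K_2$ lies in this algebra. The linear holonomy has determinant one, and so it is unipotent up to sign. Hence $\pi_1(Y)$ is virtually nilpotent.
\end{itemize}
The first three cases contradict $\chi(C)<0$. The last contradicts the surjectivity of $\pi_1(Y)\to\pi_1(C)$.
\end{proof}

\begin{remark}
We do not know whether every compact complex symplectic fourfold has virtually solvable fundamental group.
\end{remark}

\end{document}
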